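\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\rank}{rank}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\uu}{\mathsf{u}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title{The local weak limit of uniform and torsion-weighted hypertrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix $k\ge 2$ and $0\le\beta\le 2$, and choose a $k$-dimensional hypertree $C$ on $n$ vertices with probability proportional to $|H_{k-1}(C)|^\beta$. We prove that these random complexes have a local weak limit, and we characterize it as the unique solution of a variational problem. M\'esz\'aros found the limit in the determinantal case $\beta=2$ and asked whether there is one for the uniform measure, which is the case $\beta=0$.

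For the uniform measure, the limit is an explicit branching process, different from the determinantal one. We also determine the unweighted number of hypertrees up to a factor $e^{o(n^k)}$, and we prove the conjecture of Linial and Peled that almost no hypertree is collapsible.
\end{abstract}

\section{Introduction}

Write $\mathcal C(n,k)$ for the set of $k$-dimensional hypertrees on $[n]=\{1,\dots,n\}$. We study the probability measures
\[\nu^\beta_{n,k}(C)=\frac{|H_{k-1}(C)|^\beta}{Z_{n,k}(\beta)},\qquad\text{where}\quad Z_{n,k}(\beta)=\sum_{C\in\mathcal C(n,k)}|H_{k-1}(C)|^\beta .\]
Let $G^\beta_{n,k}$ be the bipartite inclusion graph between the $(k-1)$-faces and the $k$-faces of a hypertree of law $\nu^\beta_{n,k}$. M\'esz\'aros \cite{Mes} proved that $G^2_{n,k}$ converges locally to the semi-$k$-ary skeleton tree. Our main theorem covers the whole range between this measure and the uniform one.

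\begin{theorem}\label{thmMain}
For every $k\ge2$ and $0\le\beta\le2$, the graphs $G^\beta_{n,k}$ have a local weak limit, also in the quenched sense. For the uniform measure, the limit is the random tree $\mathbb T_{k,\alpha}$ defined below, where $\alpha$ is the unique solution in $(0,1)$ of
\begin{equation}\label{eqalpha}
(1-\alpha)e^{(k+1)\alpha}=1+k\alpha .
\end{equation}
\end{theorem}

We continue with the definitions and the background. A $k$-dimensional hypertree on $[n]$ is a $k$-dimensional simplicial complex $C$ with complete $(k-1)$-skeleton and $\binom{n-1}{k}$ faces of dimension $k$, whose integral homology group $H_{k-1}(C)$ is finite. Kalai \cite{Kal} extended Cayley's formula by showing that $Z_{n,k}(2)=n^{\binom{n-2}{k}}$. The measure $\nu^2_{n,k}$ is determinantal, see Lyons \cite{Lyo}. For $k=1$ there is no torsion, so every $\beta$ gives the uniform spanning tree, whose local limit was found by Grimmett \cite{Gri}.

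The theorem of \cite{Mes} has been extended in several ways. Nachmias and Peled \cite{NP} obtained the same limit for determinantal processes on all $C_4$-free biregular incidence structures of growing degree. M\'esz\'aros and Peled \cite{MP} coupled these processes with the corresponding $1$-out processes so that they differ in a vanishing proportion of their elements. M\'esz\'aros \cite{MesT} found the exponential growth rate of $|H_{k-1}|$ under $\nu^2_{n,k}$. All of these results concern determinantal measures. The existence of a limit for the uniform measure is Problem 6.1 of \cite{Mes}.

One obstacle is that the size of $\mathcal C(n,k)$ was not known even on the exponential scale. The best bounds we are aware of are due to Linial and Peled \cite{LP19}. For $k=2$, they place the $\binom{n-1}{2}$-th root of $|\mathcal C(n,2)|$ between about $0.751n$ and $(e/3-\varepsilon)n$ for some $\varepsilon>0$, where $e/3\approx0.906$.

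The rooted tree $\mathbb T_{k,\alpha}$ is a branching process in which each vertex has type $A$ or $B$. The root has type $A$. We call a vertex even or odd according to its distance from the root. The following choices are made independently.
\begin{itemize}
\item An even vertex of either type has Poisson$(k(1-\alpha))$ children of type $B$.
\item An even vertex of type $A$ also has children of type $A$. Their number is a Poisson$((k+1)\alpha)$ variable conditioned to be positive.
\item An odd vertex of type $A$ has $k$ children of type $A$.
\item An odd vertex of type $B$ has one child of type $B$ and $k-1$ children of type $A$.
\end{itemize}
Equation \eqref{eqalpha} also has the solution $0$. With this value, and with the conditioned Poisson variable read as the constant $1$, the rules above produce the semi-$k$-ary skeleton tree, see \cite[Section 2.5]{Mes} and \cite{LP19}. The two trees are different. The root has degree one with probability $e^{-k}$ in the skeleton tree, and with the larger probability $(1-\alpha)e^{-k(1-\alpha)}$ in $\mathbb T_{k,\alpha}$. For $k=2$, these are about $0.135$ and $0.161$.

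Theorem \ref{thmMain} is a consequence of the next two theorems. In Subsection \ref{secfunc} we define a set $\mathcal M_k$ of laws of random rooted trees, and two functionals on it: an entropy $\Sigma$ and a logarithmic determinant $\Lambda$. We write $B_r(G,Y)$ for the ball of radius $r$ around $Y$, rooted at $Y$.

\begin{theorem}\label{thmVar}
Let $k\ge2$ and $0\le\beta\le2$. On the set $\{\mu\in\mathcal M_k:\Lambda(\mu)>-\infty\}$, the functional $\Sigma+\beta\Lambda$ has a unique maximizer $\mu_\beta$. Let $\Phi(\beta)$ be the maximum.
\begin{enumerate}[(a)]
\item For every even $r$, finite rooted graph $T$ and $\varepsilon>0$, there is a $c>0$ such that for all large $n$,
\[\Prob\left(\left|\frac{|\{Y\in\binom{[n]}{k}: B_r(G^\beta_{n,k},Y)\cong T\}|}{\binom nk}-\mu_\beta(B_r\cong T)\right|>\varepsilon\right)\le e^{-cn^k}.\]
\item We have $Z_{n,k}(\beta)=\big((1+o(1))e^{\Phi(\beta)}n\big)^{\binom{n-1}{k}}$.
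\item If $\beta>0$, then $\binom nk^{-1}\log|H_{k-1}(C)|$ tends to $\Lambda(\mu_\beta)$ in probability under $\nu^\beta_{n,k}$.
\end{enumerate}
\end{theorem}

For $\beta=2$, part (c) is the theorem of \cite{MesT}. For $0<\beta<2$, we have no description of $\mu_\beta$ other than the variational one. For $\beta=0$, we solve the variational problem.

\begin{theorem}\label{thmUnif}
Let $k\ge2$. Then $\mu_0$ is the law of $\mathbb T_{k,\alpha}$, and
\[|\mathcal C(n,k)|=\left((1+o(1))\frac{e^{\alpha}}{1+k\alpha}\,n\right)^{\binom{n-1}{k}}.\]
\end{theorem}

For $k=2$, we get $\alpha\approx0.7164$ and $e^\alpha/(1+2\alpha)\approx0.8414$. The number $e^{-(k+1)\alpha}$ is the constant $t_k^*$ that determines the acyclicity threshold of the Linial--Meshulam complex \cite{LP16}.

A hypertree is \emph{collapsible} if its $k$-faces can be removed one by one in such a way that each of them, when it is removed, has a $(k-1)$-face lying in no other remaining $k$-face. The case $\beta=0$ of our last theorem proves Conjecture 1.3 and answers Question 1.6 of \cite{LP19}.

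\begin{theorem}\label{thmColl}
Let $k\ge2$ and $0\le\beta\le2$. There is a $c>0$ such that for all large $n$, a hypertree of law $\nu^\beta_{n,k}$ is collapsible with probability at most $e^{-cn^k}$.
\end{theorem}

In place of determinantal formulas for local probabilities, we use the strong log-concavity of $\nu^\beta_{n,k}$ \cite{ALOV}. By \cite{CGM}, it makes local statistics concentrated with error probability $e^{-cn^k}$. So a law $\mu$ must be the limit as soon as the hypertrees that look locally like $\mu$ have probability $e^{-o(n^k)}$. This turns the problem into a counting problem on the exponential scale.

\section{Preliminaries}

From now on $k\ge2$ and $\beta\in[0,2]$ are fixed, $C_n$ is a hypertree of law $\nu^\beta_{n,k}$, and
\[K=k+1,\qquad N=\binom nk,\qquad R=\binom{n-1}{k}.\]
Then $\binom nK=Rn/K$ and $N-R=O(N/n)$. We call the $K$-element subsets of $[n]$ \emph{faces} and the $k$-element subsets \emph{ridges}. Two distinct ridges lie in at most one common face. A \emph{complex} is a set $F$ of faces. Its boundary matrix $A_F$ has a row for each of the $N$ ridges and a column for each $X\in F$. The $(Y,X)$ entry is $\pm1$ if $Y\subset X$, and $0$ otherwise. The hypertrees are the complexes with $R$ faces and linearly independent columns.

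\subsection{Local weak convergence}

An \emph{incidence graph} is a locally finite bipartite graph whose two classes are called ridges and faces, and in which every face has degree $K$. Roots are always ridges. A complex $F$ gives an incidence graph $G(F)$ on $\binom{[n]}{k}\cup F$. For an even $r$, a finite rooted graph $T$ and a set $S$ of ridges, let
\[f_{r,T,S}(F)=|\{Y\in S: B_r(G(F),Y)\cong T\}|.\]
We omit $S$ if it consists of all the ridges. Let $\mu$ be the law of a random connected rooted incidence graph. We write $F_n\to\mu$ if $f_{r,T}(F_n)/N\to\mu(B_r\cong T)$ for all $r$ and $T$. Random complexes converge in the \emph{annealed} sense if this holds in expectation, and in the \emph{quenched} sense if it holds in probability. The same definitions apply to graphs with colored edges.

\begin{lemma}\label{lemLip}
Adding a face to $F$ changes $f_{r,T,S}(F)$ by at most a constant depending on $k,r,T$.
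\end{lemma}
\begin{proof}
If the contribution of $Y$ changes, then $G(F)$ has a path of length at most $r-2$ from a ridge of the new face to $Y$. Since the old or the new ball around $Y$ is isomorphic to $T$, all the vertices of this path have degree at most $|V(T)|$. The number of such paths is bounded.
\end{proof}

A \emph{model} of $\mu$ is a sequence of families $\mathcal F_n$ of complexes on $[n]$, nonempty for large $n$, such that $F_n\to\mu$ and $|F_n|/N\to1$ for every choice of $F_n\in\mathcal F_n$. Its \emph{rate} is
\[\liminf_{n\to\infty}\frac1N\log\sum_{F\in\mathcal F_n}n^{-|F|}.\]
If $\mu^j\to\mu$ weakly and each $\mu^j$ has a model of rate at least $s$, then so does $\mu$, by a diagonal argument.

\subsection{Gram determinants}

Let $\Delta(F)=\det(A_F^TA_F)$. We need Kalai's formula and the following identity from \cite[Section 2.4]{Mes}, which holds for every complex $F$:
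\begin{equation}\label{eqdet}
\nu^2_{n,k}(\{C:F\subset C\})=n^{-|F|}\Delta(F).
\end{equation}
Taking $F$ to be a hypertree $C$, we get
\begin{equation}\label{eqgram}
\Delta(C)=n^{\binom{n-2}{k-1}}|H_{k-1}(C)|^2=e^{o(N)}|H_{k-1}(C)|^2 .
\end{equation}
Every column has squared length $K$, so $\Delta(C)\le K^{R-|F|}\Delta(F)$ whenever $F\subset C$. In particular, $1\le|H_{k-1}(C)|\le K^{R/2}$.

\begin{lemma}\label{lemExt}
If $\Delta(F)>0$, then
\[\sum_{C\in\mathcal C(n,k),\,C\supset F}\Delta(C)^{\beta/2}\ge (n/K)^{R-|F|}\Delta(F)^{\beta/2}.\]
\end{lemma}
\begin{proof}
By \eqref{eqdet}, we have $\sum_{C\supset F}\Delta(C)=n^{R-|F|}\Delta(F)$. Since $0\le\beta\le2$, every term satisfies $\Delta(C)^{1-\beta/2}\le K^{R-|F|}\Delta(F)^{1-\beta/2}$. The lemma follows by dividing.
\end{proof}

The case $F=\emptyset$ and the trivial bound $|\mathcal C(n,k)|\le(en/K)^R$ show that
\begin{equation}\label{eqcrude}
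\Phi_n:=\frac1N\log\frac{Z_{n,k}(\beta)}{n^R}\quad\text{is a bounded sequence.}
\end{equation}

\subsection{Strongly log-concave measures}

A homogeneous polynomial with nonnegative coefficients is \emph{strongly log-concave} if it and all of its nonzero iterated partial derivatives are log-concave on the positive orthant. We use two known results.
\begin{itemize}
\item (Anari, Liu, Oveis Gharan and Vinzant \cite[Corollary 1.8]{ALOV}.) If $L$ is positive semidefinite and $0\le\gamma\le1$, then $\sum_{|S|=R}\det(L_S)^\gamma\prod_{i\in S}z_i$ is strongly log-concave. Here $L_S$ is a principal submatrix and $0^0=0$.\footnote{In \cite{ALOV}, log-concavity is stated at the all-ones vector. The other positive vectors are reached by multiplying $L$ on both sides by a positive diagonal matrix, and for $\gamma=0$ by taking a limit.}
\item (Cryan, Guo and Mousa \cite[Corollary 2]{CGM}.) Let $S$ be a random $R$-element set such that $\E\prod_{i\in S}z_i$ is strongly log-concave. If exchanging one element changes a function $f$ by at most $b$, then $\Prob(|f(S)-\E f(S)|\ge t)\le2\exp(-t^2/(2Rb^2))$.
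\end{itemize}
By \eqref{eqgram}, the first result applies to the generating polynomial of $C_n$, with $\gamma=\beta/2$. The second result and Lemma \ref{lemLip} then give a $c=c(k,r,T)>0$ such that for all $S$ and $\varepsilon>0$,
\begin{equation}\label{eqconc}
\Prob\big(|f_{r,T,S}(C_n)-\E f_{r,T,S}(C_n)|\ge\varepsilon N\big)\le2e^{-c\varepsilon^2N}.
\end{equation}

\begin{lemma}\label{lemSpread}
For every complex $F$ and ridge $Y$, we have
\[\Prob(F\subset C_n)\le(eK/n)^{|F|}\qquad\text{and}\qquad\E\,2^{\deg Y}\le e^K,\]
where the degree is taken in $G(C_n)$. For fixed $r$, the ball $B_r(G(C_n),Y)$ has bounded expected size, and the probability that it contains a cycle or a given ridge $Y'\ne Y$ is $O(1/n)$.
\end{lemma}
\begin{proof}
By symmetry, each face is in $C_n$ with probability $K/n$. The logarithm of the generating polynomial lies below its tangent at the all-ones vector, so
\[\E\prod_{X\in C_n}z_X\le\exp\Big(\frac Kn\sum_X(z_X-1)\Big).\]
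For the first bound take $z_X=n/K$ for $X\in F$, and for the second take $z_X=2$ for $X\supset Y$. The other variables are set to $1$.

There are $O(n^j)$ sequences of $j$ distinct faces in which every face has a ridge that equals $Y$ or lies in an earlier face. In only $O(n^{j-1})$ of them does the last face have a second ridge that equals $Y$ or $Y'$ or lies in an earlier face. If the ball contains a cycle or $Y'$, then $C_n$ contains a sequence of the latter kind of bounded length. So the remaining claims follow from the first bound.
\end{proof}

Thus every subsequence of $(C_n)$ has a further subsequence with an annealed limit. This limit is supported on trees, and its root degree has an exponential tail. By \eqref{eqconc}, the convergence is also quenched.

The next lemma combines \eqref{eqconc} with the usual counting argument for quasirandom hypergraphs, see for example \cite{Gow}.

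\begin{lemma}\label{lemInd}
Let $Y_0,\dots,Y_k$ be the ridges of a deterministic face. For all even $r$ and all $T_0,\dots,T_k$,
\[\Prob\big(B_r(G(C_n),Y_i)\cong T_i\text{ for all }i\big)=\prod_{i=0}^k\Prob\big(B_r(G(C_n),Y_i)\cong T_i\big)+o(1).\]
\end{lemma}
\begin{proof}
Let $\zeta_i(Y)$ be the indicator of $B_r(G(C_n),Y)\cong T_i$, and let $p_i$ be its mean. By symmetry, the left hand side is the expected average of $\prod_i\zeta_i(\{v_0,\dots,v_k\}\setminus\{v_i\})$ over all sequences of distinct $v_0,\dots,v_k$. Replace the factors by their means one at a time. If we fix $v_i$ in the $i$-th step, then every other factor misses one of the remaining $k$ variables. So the error in this step is at most
\[O(n^{-k})\max_{h_1,\dots,h_k}\Big|\sum_{u}\big(\zeta_i(\{u_1,\dots,u_k\})-p_i\big)\prod_{j=1}^kh_j(u)\Big|.\]
Here $u\in[n]^k$ has distinct coordinates, and $h_j:[n]^k\to[0,1]$ does not depend on the $j$-th coordinate. By multilinearity we may assume that the $h_j$ take values in $\{0,1\}$, which leaves $2^{kn^{k-1}}=e^{o(N)}$ choices. For each choice, splitting the sum according to the relative order of the $u_j$ gives $k!$ terms of the form $f_{r,T_i,S}(C_n)-\E f_{r,T_i,S}(C_n)$. By \eqref{eqconc} and the union bound, the expected error tends to $0$.
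\end{proof}

\subsection{The functionals $\Sigma$ and $\Lambda$}\label{secfunc}

The functional $\Sigma$ is a variant of the entropy that Bordenave and Caputo \cite{BC} introduced for sparse graphs.

A \emph{palette} is a finite set $\mathcal A$ of colors, partitioned into \emph{classes}, together with positive integers $(\ell_a)_{a\in\mathcal A}$ such that $\sum_{a\in\phi}\ell_a=K$ for every class $\phi$. A \emph{coloring} of an incidence graph assigns a class $\phi$ to each face, and colors the $K$ edges at this face so that each $a\in\phi$ is used $\ell_a$ times. The \emph{profile} $d_Y\in\mathbb N_0^{\mathcal A}$ of a ridge $Y$ counts the edges of each color at $Y$. We write $d!=\prod_ad(a)!$.

A law $P$ on $\mathbb N_0^{\mathcal A}$ is \emph{balanced} if it has finite second moments and there is a probability vector $(q_\phi)$ such that $\E_Pd(a)=\ell_aq_\phi$ for all $\phi$ and $a\in\phi$. In this case we set
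\[h(P)=-\sum_dP(d)\log\big(P(d)\,d!\big),\qquad D_\phi=k!\,q_\phi^k\prod_{a\in\phi}\frac{\ell_a^{\ell_a}}{\ell_a!},\qquad\Sigma(P)=h(P)+\sum_\phi q_\phi\log D_\phi-k,\]
with $0\log0=0$. These quantities are finite. They are continuous along weakly convergent sequences with bounded second moments, since the tails of the sum $h(P)$ are controlled by $\log d!\le\|d\|_1\log\|d\|_1$ and $-p\log p\le p\|d\|_1+e^{-\|d\|_1}$. For $h$, this does not require the laws to be balanced.

A balanced $P$ defines a colored Galton--Watson tree $\GW(P)$. The profile of the root has law $P$. A face entered through an edge of color $a$ has $k$ children, joined to it by edges of the remaining colors prescribed by its class. A ridge entered through an edge of color $a$ has profile $d$, the entering edge included, with probability $d(a)P(d)/\E_Pd(a)$.

A \emph{local rule} $\chi$ colors every incidence graph $G$ from a fixed palette so that, for some fixed $r$, the color of an edge $YX$ is a function of the isomorphism type of $B_r(G,Y)$ with this edge distinguished. If $\mu$ is the law of a rooted incidence graph, let $P_{\mu,\chi}$ be the law of the profile of its root. We define $\mathcal M_k$ as the set of those $\mu$ which are supported on trees and for which $P_{\mu,\chi}$ is balanced for every local rule $\chi$. This condition is a form of unimodularity. For $\mu\in\mathcal M_k$, let
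\[\Sigma(\mu)=\inf_\chi\Sigma(P_{\mu,\chi})\in[-\infty,\infty).\]

For the second functional, we need a standard fact about spectral measures.

\begin{lemma}\label{lemSpec}
Let $\mu$ be supported on trees, and let $F_n\to\mu$. Then the eigenvalue distribution of $A_{F_n}A_{F_n}^T$ converges weakly to a probability measure $\rho_\mu$ that depends only on $\mu$.
\end{lemma}
\begin{proof}
In $A_{F_n}$, replace by zero the rows of the ridges of degree larger than $L$. The resulting matrices have bounded norm. The moments of the corresponding eigenvalue distributions are averages of bounded local functions, and the signs have no effect on a ball that is a tree. Hence these distributions converge to a limit depending only on $\mu$ and $L$. By interlacing, the truncation changes the distribution function by at most $2\mu(\deg o>L)+o(1)$, where $o$ is the root. Now let $L\to\infty$.
\end{proof}

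If $\mu$ is supported on trees and has a model, we put
\[\Lambda(\mu)=\frac12\int\log t\,d\rho_\mu(t)\in[-\infty,\infty).\]
Lemma \ref{lemModel} below shows that every $\mu\in\mathcal M_k$ has a model. Along a model, the eigenvalue distributions have bounded means $K|F_n|/N$. Therefore, for every $\varepsilon>0$,
\begin{equation}\label{eqlogdet}
\frac1N\log\det(\varepsilon I+A_{F_n}A_{F_n}^T)\to\int\log(\varepsilon+t)\,d\rho_\mu(t),
\end{equation}
and the right hand side decreases to $2\Lambda(\mu)$ as $\varepsilon\downarrow0$.

\subsection{Another description of $\mathbb T_{k,\alpha}$}\label{secother}

A Poisson$(x)$ variable conditioned to be at least $2$ has mean $x+x^2/(e^x-1-x)$. This mean increases strictly from $2$ to $\infty$, so it equals $K$ for exactly one $x>0$. We fix this $x$. Clearly $x<K$, and $x>k$ because $e^k>1+k+k^2$. With $\alpha=x/K$, the equation for $x$ is equivalent to \eqref{eqalpha}. We obtain
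\begin{equation}\label{eqx}
k(1-\alpha)<1,\qquad e^x-1=\frac{x}{1-\alpha},\qquad e^x-1-x=\frac{\alpha x}{1-\alpha}.
\end{equation}

Consider the palette with classes $\{\cc\}$ and $\{\mm,\uu\}$, where $\ell_\cc=K$, $\ell_\mm=1$ and $\ell_\uu=k$. The letters stand for core, matched and unmatched. For $a\in[0,1]$, define a law $P_a$ as follows. With probability $1-a$, we have $d(\mm)=1$ and $d(\cc)=0$. With probability $a$, we have $d(\mm)=0$, and $d(\cc)$ is Poisson$(x)$ conditioned to be at least $2$. Independently of this, $d(\uu)$ is Poisson$(k(1-a))$.

The law $P_a$ is balanced, with $q_{\{\cc\}}=a$, $D_{\{\cc\}}=(Ka)^k$ and $D_{\{\mm,\uu\}}=(k(1-a))^k$. Moreover,
\[h(P_a)=-a\log a-(1-a)\log(1-a)+a\log\frac{e^x-1-x}{x^K}+k(1-a)\big(1-\log(k(1-a))\big).\]
Using \eqref{eqx}, we get
\[\Sigma(P_a)=(k-1)a\log a-(1-a)\log(1-a)-ka-a\log\big(\alpha^{k-1}(1-\alpha)\big).\]
The derivative in $a$ is $\log\frac{a^{k-1}(1-a)}{\alpha^{k-1}(1-\alpha)}$. The function $a^{k-1}(1-a)$ decreases on $[1-1/k,1]$, and this interval contains $\alpha$. Therefore,
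\begin{equation}\label{eqmax}
\max_{1-1/k\le a\le1}\Sigma(P_a)=\Sigma(P_\alpha)=-k\alpha-\log(1-\alpha)=\log\frac{e^\alpha}{1+k\alpha}.
\end{equation}

\begin{lemma}\label{lemSame}
Forgetting the colors of $\GW(P_\alpha)$ gives $\mathbb T_{k,\alpha}$.
\end{lemma}
\begin{proof}
Give type $B$ to the ridges entered through $\mm$ and to the faces entered through $\uu$. Give type $A$ to all the other vertices. The only rule to be checked is the number of type $A$ children of a type $A$ ridge. For a ridge entered through $\cc$, size-biasing shows that this number equals $j\ge1$ with probability $x^j/(j!(e^x-1))$. For the root and for a ridge entered through $\uu$, it equals $1$ with probability $1-\alpha$, and $j\ge2$ with probability $\alpha x^j/(j!(e^x-1-x))$. By \eqref{eqx}, this is the same law.
\end{proof}

\section{The local weak limit of $G^\beta_{n,k}$}

Suppose that a vector $d_Y\in\mathbb N_0^{\mathcal A}$ is given for every ridge $Y$. A \emph{half-edge} of color $a$ at $Y$ is a triple $(Y,a,i)$ with $1\le i\le d_Y(a)$. A \emph{block} of class $\phi$ over a face $X$ consists of one half-edge at each ridge of $X$, such that $\ell_a$ of them have color $a$ for every $a\in\phi$. A colored complex with profiles $(d_Y)$ corresponds to exactly $\prod_Yd_Y!$ partitions of the half-edges into blocks.

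If the $d_Y$ are independent with a balanced law $P$, then the expected number of blocks of class $\phi$ over $X$ is
\begin{equation}\label{eqblocks}
K!\prod_{a\in\phi}\frac{(\ell_aq_\phi)^{\ell_a}}{\ell_a!}=Kq_\phi D_\phi.
\end{equation}
Similarly, given a half-edge with a color in $\phi$ at a ridge of $X$, the expected number of blocks over $X$ that contain it is $D_\phi$.

\subsection{An upper bound}

We write $\Ent$ for Shannon entropy. The next proof uses the random ordering method of Radhakrishnan \cite{Rad} and of Linial and Luria \cite{LL}.

\begin{proposition}\label{propUpper}
Assume that $C_n$ converges to $\mu$ along a subsequence. Then $\mu\in\mathcal M_k$, and along this subsequence
\[\Ent(C_n)\le R\log n+N\Sigma(P_{\mu,\chi})+o(N)\]
for every local rule $\chi$.
\end{proposition}
\begin{proof}
Color $G(C_n)$ by $\chi$, and let $P=P_{\mu,\chi}$. For $a\in\phi$, the sum $\sum_Yd_Y(a)$ is $\ell_a$ times the number of faces of class $\phi$. The degrees have uniform exponential tails, so we can pass to the limit. We find that $P$ is balanced, and that the expected number of faces of class $\phi$ is $(q_\phi+o(1))R$. In particular, $\mu\in\mathcal M_k$.

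Choose uniformly one of the partitions into blocks that correspond to $C_n$, and list its blocks in a uniform random order $e_1,\dots,e_R$. Let $d=(d_Y)$. The sequence $(d,e_1,\dots,e_R)$ determines $C_n$, and given $C_n$ it is uniform on $R!\prod_Yd_Y!$ values. Hence
\begin{equation}\label{eqchain}
\Ent(C_n)+\log R!\le\sum_Y\big(\Ent(d_Y)-\E\log d_Y!\big)+\sum_{i=1}^R\Ent(e_i\mid d,e_1,\dots,e_{i-1}).
\end{equation}
The first sum is $Nh(P)+o(N)$.

Give a block $e$ of class $\phi$ the weight $w(e)=1/D_\phi$ if $q_\phi>0$, and $w(e)=1$ otherwise. Let $W_i$ be the total weight of the blocks, over all faces of the simplex, that are disjoint from $e_1,\dots,e_{i-1}$. By the inequalities of Gibbs and Jensen,
\[\Ent(e_i\mid d,e_1,\dots,e_{i-1})\le\log\E W_i-\E\log w(e_i)=\log\E W_i+\sum_\phi q_\phi\log D_\phi+o(1).\]
Lemma \ref{lemInd}, uniform integrability and \eqref{eqblocks} give $\E W_1=(1+o(1))K\binom nK=(1+o(1))Rn$. The number of blocks over faces of $C_n$ is at most
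\[\sum_{X\in C_n}\prod_{Y\subset X}\deg Y\le\sum_Y(\deg Y)^{K+1},\]
which has expectation $O(N)$. Every other block meets $K$ different blocks $e_j$, because two ridges determine a face. Given the partition, such a block contributes to $W_i$ with probability at most $((R-i+1)/R)^K$. Thus, uniformly in $i$,
\[\E W_i\le Rn\left(\Big(\frac{R-i+1}{R}\Big)^K+o(1)\right).\]
It follows that $\sum_i\log\E W_i\le R\log(Rn)-KR+o(N)$. Substituting this and $\log R!=R\log R-R+o(N)$ into \eqref{eqchain} proves the proposition.
\end{proof}

\subsection{Complexes with a prescribed limit}

We construct complexes by a random greedy packing of blocks. The analysis follows the branching process method of Spencer \cite{Spe}.

\begin{proposition}\label{propGreedy}
Let $P$ be balanced. Assume that the color of each edge at the root of $\GW(P)$ is almost surely a measurable function of the uncolored tree with this edge distinguished. Then the law of the uncolored tree has a model of rate at least $\Sigma(P)$.
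\end{proposition}
\begin{proof}
Discard the classes with $q_\phi=0$, and fix $\tau>0$. Let $d=(d_Y)$ consist of independent vectors of law $P$. Each block of class $\phi$ receives an independent Poisson process of \emph{marks} on $[0,\tau]$, of intensity $1/(D_\phi n)$. Go through the marks in increasing order of time, and accept a marked block if it is disjoint from all the blocks accepted before. Let $M$ be the set of accepted blocks, and let $t_e$ be the acceptance time of $e\in M$. Keeping only the first accepted block over each face, we get a colored complex $F$. Since $P$ has finite second moments, the expected number of pairs of marks over a common face is $O(N/n)$. So $|M|-|F|=o(N)$ with high probability.

\smallskip\noindent\emph{The local limit.}
Fix a half-edge at $Y$ with a color in $\phi$. The faces containing $Y$ have no other ridge in common. Hence the number of blocks through this half-edge is a sum of $n-k$ independent, identically distributed variables of mean $D_\phi$. By the law of large numbers, the total intensity of these blocks tends to $1$ in probability. This remains true if boundedly many profiles are prescribed.

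It follows that the incidence graph of the ridges and the marks converges to the following tree. The root has a profile of law $P$. Every half-edge, including the one through which a ridge is entered, carries an independent Poisson process of new marks of intensity $1$ on $[0,\tau]$. Each new mark leads to $k$ new ridges, with colors and profiles chosen as in $\GW(P)$. Indeed, the probability of seeing a given finite tree around a ridge is a sum over its embeddings. Each term is the product of the probabilities of the profiles, the intensities of the marks, and the probability that there is no further mark at an interior half-edge. The last factor tends to $e^{-\tau}$ per half-edge, and summing over the embeddings gives the stated limit. For two disjoint root ridges, the same computation gives the product of the two limits. So the convergence is quenched, by Chebyshev's inequality.

Whether a mark is accepted depends only on the chains of intersecting marked blocks with decreasing times that start from it. In the limit tree, the expected number of such chains with $j$ steps is at most $(K\tau)^j/j!$. Thus the outcome of the greedy procedure converges too. Splitting each ridge into its half-edges cuts the limit tree into independent clusters, whose shapes and times are independent of the colors and profiles. Let $u(t)$ be the probability that a half-edge at the root is uncovered at time $t$. It gets covered by time $t$ if and only if it has a mark at some time $s\le t$ whose other $k$ half-edges are uncovered at time $s$ in their own subtrees. Therefore,
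\[u(t)=\exp\Big(-\int_0^tu(s)^k\,ds\Big),\qquad\text{so}\quad u'=-u^K\quad\text{and}\quad u(t)=(1+kt)^{-1/k}.\]
Put $\delta=u(\tau)$. We conclude that $F$ converges to the tree obtained from $\GW(P)$ by deleting each face, with its descendants, independently with probability $\delta$.

\smallskip\noindent\emph{The probability of an outcome.}
Let $W(t)$ be the total intensity of the blocks that are disjoint from those accepted before time $t$. With suitable deterministic error terms, the following statements hold on an event $\mathcal E$ of probability $1-o(1)$.
\begin{enumerate}[(i)]
\item There are $KN+o(N)$ half-edges, and $\prod_YP(d_Y)d_Y!=e^{-Nh(P)+o(N)}$.
\item Both $M$ and $F$ have $(1-\delta)q_\phi N+o(N)$ elements of class $\phi$, and the local statistics of $F$ are within $o(1)$ of their limit.
\item We have $\prod_{e\in M}u(t_e)^K\ge e^{-KN}$.
\item We have $\int_0^\tau W(t)\,dt=|M|+o(N)$.
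\end{enumerate}
Here (i) is the law of large numbers, and (ii) follows from the local convergence and the uniform integrability of the $d_Y$. The logarithm of the product in (iii) is a sum over the covered half-edges. Divided by $N$, it tends in probability to $K\int_0^\tau u^K\log u\,dt=K\int_\delta^1\log s\,ds>-K$. Finally, $|M|-\int_0^\tau W$ is a compensated counting process at time $\tau$. It has mean $0$ and variance $\E|M|=O(N)$, which gives (iv).

Given $d$, the outcome $(M,(t_e))$ has density $\exp(-\int_0^\tau W)\prod_{e\in M}(D_{\phi(e)}n)^{-1}$, where $\phi(e)$ is the class of $e$. On $\mathcal E$, multiplying this density by $e^{KN}\prod_eu(t_e)^K$ can only increase it. We then integrate over the times, using $\int_0^\infty u^K=1$. Given $d$, the probability that $\mathcal E$ holds and a particular $M$ is accepted is therefore at most
\[n^{-|M|}\exp\Big(N\Big(k-\sum_\phi q_\phi\log D_\phi+O(\delta)\Big)+o(N)\Big).\]

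Now fix a colored complex $F_0$. Below, $\eta$ denotes quantities that tend to $0$ with $\delta$. If $\mathcal E$ holds and $F=F_0$, then $d$ is obtained from the profiles of $F_0$ by adding $K\delta N+o(N)$ half-edges. This leaves at most $e^{\eta N+o(N)}$ choices for $d$. The $o(N)$ discarded blocks lie over faces of $F_0$, so there are $e^{o(N)}$ choices for their faces and colors. After this, there are at most $\prod_Yd_Y!$ choices for $M$. Using (i) and $|M|\ge|F_0|$, we obtain
\[\Prob(\mathcal E\text{ and }F=F_0)\le n^{-|F_0|}\exp\big(-N\Sigma(P)+\eta N+o(N)\big).\]
Sum this over all $F_0$ that can occur on $\mathcal E$, and let $\tau$ tend to infinity slowly with $n$. We get a model of $\GW(P)$, consisting of colored complexes, of rate at least $\Sigma(P)$.

\smallskip\noindent\emph{Forgetting the colors.}
Let $\varepsilon>0$. By assumption, the colors at the root of $\GW(P)$ can be guessed from an uncolored ball of finite radius so that the expected number of correct guesses exceeds $K-\varepsilon$. For large $n$, these guesses are correct on all but at most $2\varepsilon N$ of the $KN+o(N)$ edges of any member of our model. As $\varepsilon$ is arbitrary, each uncolored complex comes from only $e^{o(N)}$ members. So forgetting the colors does not change the rate.
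\end{proof}

\begin{lemma}\label{lemModel}
Every $\mu\in\mathcal M_k$ has a model of rate at least $\Sigma(\mu)$.
\end{lemma}
\begin{proof}
Fix $r\ge K$. For adjacent vertices $v,w$ of an incidence graph, define messages $\omega_j(v,w)$ as follows. Let $\omega_0$ be constant. Let $\omega_{j+1}(v,w)$ be the multiset $\{\omega_j(z,v):z\sim v,\ z\ne w\}$ if $\deg v\le r$, and a special symbol otherwise. The \emph{label} of an edge is the list of the messages $\omega_0,\dots,\omega_r$ in both directions. There are finitely many labels. Let the class of a face be the multiset of the labels at it, and let the color of an edge be its label together with the class of its face. This is a local rule $\chi_r$. Put $P=P_{\mu,\chi_r}$.

At every vertex of $\GW(P)$, the multiset of colors is one that occurs in a graph colored by $\chi_r$. So the messages recorded in the colors satisfy the recursion above. By induction on $j$, they are the true messages of the underlying tree. In particular, the tree determines its coloring. By Proposition \ref{propGreedy}, its law $\mu^r$ has a model of rate at least $\Sigma(P)\ge\Sigma(\mu)$.

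If $s\le r$ and $T$ has maximum degree at most $r$, then the messages arriving at the root of a tree tell whether $B_s\cong T$. This event is thus determined by the profile of the root, so it has the same probability under $\mu^r$ and $\mu$. Hence $\mu^r\to\mu$, and the lemma follows.
\end{proof}

\subsection{From complexes to hypertrees}

\begin{proposition}\label{propComplete}
Let $\mu$ be supported on trees. Assume that it has a model of rate at least $s>-\infty$, and that $\Lambda(\mu)>-\infty$. Then it has a model $(\mathcal H_n)$ consisting of hypertrees such that
\[\sum_{C\in\mathcal H_n}|H_{k-1}(C)|^\beta\ge n^R\exp\big(N(s+\beta\Lambda(\mu))-o(N)\big).\]
\end{proposition}
\begin{proof}
Let $(\mathcal F_n)$ be the given model. All the estimates below are uniform in $F\in\mathcal F_n$. Take $\varepsilon\in(0,1)$ with $\rho_\mu(\{\varepsilon\})=0$, and let $j$ be the number of eigenvalues of $A_FA_F^T$ larger than $\varepsilon$. By Lemma \ref{lemSpec}, we have $j/N\to\rho_\mu((\varepsilon,\infty))$, and the product of these eigenvalues is at least $e^{2N\Lambda(\mu)-o(N)}$. The sum of $\Delta(F')$ over the $j$-element subsets $F'\subset F$ is the $j$-th elementary symmetric polynomial of the eigenvalues, so it is at least this product.

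Since $\Lambda(\mu)>-\infty$, we have $\rho_\mu(\{0\})=0$. Letting $\varepsilon$ tend to $0$ slowly, we get $j=N-o(N)$ and $\binom{|F|}{j}=e^{o(N)}$. Thus we can choose, for every $F\in\mathcal F_n$, a subset $F'$ with
\[|F\setminus F'|=o(N)\qquad\text{and}\qquad\Delta(F')\ge e^{2N\Lambda(\mu)-o(N)}.\]
Let $\mathcal F_n'$ be the family of the chosen subsets. Since $\binom nK\le Nn$, the complexes $F$ that lead to a given $F'$ satisfy
\[\sum_Fn^{-|F|}\le n^{-|F'|}\sum_{i\le o(N)}\frac{N^i}{i!}=n^{-|F'|}e^{o(N)}.\]
Hence $\sum_{F'\in\mathcal F'_n}n^{-|F'|}\ge e^{Ns-o(N)}$.

Let $\mathcal H_n$ be the set of hypertrees that contain a member of $\mathcal F_n'$. Each of them differs in $o(N)$ faces from a member of $\mathcal F_n$, so $(\mathcal H_n)$ is a model of $\mu$ by Lemma \ref{lemLip}. A hypertree contains at most $e^{o(N)}$ members of $\mathcal F'_n$, because these have size $R-o(N)$. By \eqref{eqgram} and Lemma \ref{lemExt},
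\[\sum_{C\in\mathcal H_n}|H_{k-1}(C)|^\beta\ge e^{-o(N)}\sum_{F'\in\mathcal F'_n}(n/K)^{R-|F'|}\Delta(F')^{\beta/2}\ge n^Re^{N(s+\beta\Lambda(\mu))-o(N)}.\qedhere\]
\end{proof}

\subsection{The proof of Theorem \ref{thmVar}}

Let $\Phi(\beta)$ be the supremum of $\Sigma+\beta\Lambda$ over the set in the theorem. Lemma \ref{lemModel} and Proposition \ref{propComplete} give $\liminf\Phi_n\ge\Phi(\beta)$.

Choose a subsequence along which $\Phi_n$ tends to its upper limit and $C_n$ converges to some $\mu$. By Proposition \ref{propUpper}, we have $\mu\in\mathcal M_k$. For every $\varepsilon>0$,
\[1\le|H_{k-1}(C_n)|^2\le\Delta(C_n)\le\varepsilon^{-(N-R)}\det(\varepsilon I+A_{C_n}A_{C_n}^T).\]
The convergence is quenched, so \eqref{eqlogdet} shows that $\Lambda(\mu)\ge0$, and that
\begin{equation}\label{eqtors}
\log|H_{k-1}(C_n)|\le N\Lambda(\mu)+o(N)\quad\text{with probability }1-o(1).
\end{equation}
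As $\log|H_{k-1}(C_n)|=O(N)$, this bound also holds in expectation. The definition of $\nu^\beta_{n,k}$ gives
\begin{equation}\label{eqfree}
\log Z_{n,k}(\beta)=\Ent(C_n)+\beta\,\E\log|H_{k-1}(C_n)|.
\end{equation}
Combining this with Proposition \ref{propUpper}, we get $\limsup\Phi_n\le\Sigma(\mu)+\beta\Lambda(\mu)\le\Phi(\beta)$. So the supremum is attained, it is finite by \eqref{eqcrude}, and $\Phi_n\to\Phi(\beta)$. This proves (b).

\begin{lemma}\label{lemCrit}
Let $\mu$ be supported on trees. Assume that it has a model of rate at least $s$, that $\Lambda(\mu)>-\infty$, and that $s+\beta\Lambda(\mu)\ge\Phi(\beta)$. Then the full sequence $C_n$ converges to $\mu$.
\end{lemma}
\begin{proof}
By (b), the model given by Proposition \ref{propComplete} satisfies $\Prob(C_n\in\mathcal H_n)\ge e^{-o(N)}$. On this event, $f_{r,T}(C_n)/N=\mu(B_r\cong T)+o(1)$. By \eqref{eqconc}, this is only possible if $\E f_{r,T}(C_n)/N\to\mu(B_r\cong T)$.
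\end{proof}

By Lemma \ref{lemModel}, every maximizer satisfies the assumptions of Lemma \ref{lemCrit}. Hence the maximizer is unique, and it is the limit of $C_n$. Part (a) now follows from \eqref{eqconc}.

Finally, let $\beta>0$. By (b), \eqref{eqfree} and Proposition \ref{propUpper}, we have $\E\log|H_{k-1}(C_n)|\ge N\Lambda(\mu_\beta)-o(N)$. Together with \eqref{eqtors}, which now holds along the full sequence, and the bound $\log|H_{k-1}(C_n)|=O(N)$, this gives (c). \qed

\section{The proof of Theorem \ref{thmUnif}}

In this section $\beta=0$.

\subsection{Free edges}

For an edge $YX$ of an incidence graph, where $Y$ is the ridge, we define $\theta(Y,X)\in\{1,2,\dots,\infty\}$ recursively. For $j\ge1$, we let $\theta(Y,X)\le j$ if and only if every face $X'\ne X$ at $Y$ has a ridge $Y'\ne Y$ with $\theta(Y',X')\le j-1$. This property depends only on the ball of radius $2j$ around $Y$. With $\max\emptyset=0$, we have
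\begin{equation}\label{eqtheta}
\theta(Y,X)=1+\max_{X'\sim Y,\,X'\ne X}\ \min_{Y'\sim X',\,Y'\ne Y}\theta(Y',X').
\end{equation}
The edge is \emph{free} if $\theta(Y,X)<\infty$. In a tree, this means that $X$ can be removed through $Y$ after finitely many collapses. Induction on $\theta$ shows that for every complex $F$,
\begin{equation}\label{eqcycle}
\text{if $A_Fz=0$ and $X$ is incident to a free edge of $G(F)$, then $z(X)=0$.}
\end{equation}

\subsection{The lower bound}

\begin{lemma}\label{lemFree}
Almost surely, the free edges of $\GW(P_\alpha)$ are exactly the edges of color $\mm$. Consequently, $\mathbb T_{k,\alpha}$ has a model of rate at least $\Sigma(P_\alpha)$.
\end{lemma}
\begin{proof}
Let $YX$ have color $\mm$. Every other edge $YX'$ at $Y$ has color $\uu$, and $X'$ has a unique edge of color $\mm$. Call the latter edges the predecessors of $YX$. An infinite chain of predecessors follows a non-backtracking path, so it eventually moves away from the root. In this direction the predecessors form a Galton--Watson process of mean $k(1-\alpha)<1$. So almost surely there is no infinite chain, and every edge of color $\mm$ is free by K\H{o}nig's lemma.

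Suppose that some edge $YX$ of another color is free, and choose it with minimal $\theta$. By the definition of $P_\alpha$, there is an edge $YX'$ of color $\cc$ or $\mm$ with $X'\ne X$. None of the other edges at $X'$ has color $\mm$, but by \eqref{eqtheta} one of them has a smaller $\theta$. This is a contradiction.

Thus the tree determines its coloring, and we can apply Proposition \ref{propGreedy} and Lemma \ref{lemSame}.
\end{proof}

The rank computation in the next lemma follows Bordenave, Lelarge and Salez \cite{BLS} and Linial and Peled \cite{LP16}. The use of integrality goes back to L\"uck \cite{Luc}.

\begin{lemma}\label{lemRank}
The law $\mu$ of $\mathbb T_{k,\alpha}$ satisfies $\Lambda(\mu)\ge0$.
\end{lemma}
\begin{proof}
Take a sequence $F_n$ from a model of $\mu$. It is enough to show that $\rank A_{F_n}=N-o(N)$. Indeed, the product of the nonzero eigenvalues of $A_{F_n}A_{F_n}^T$ is a positive integer, so then $\det(\varepsilon I+A_{F_n}A_{F_n}^T)\ge\varepsilon^{o(N)}$, and \eqref{eqlogdet} applies.

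Let $j_n$ tend to infinity slowly. Delete from $F_n$ the faces that have an edge with $\theta\le j_n$, and call the result $F_n'$. By Lemma \ref{lemFree}, $F_n'$ converges to the component of the root in the subgraph of color $\cc$ of $\GW(P_\alpha)$. With probability $1-\alpha$, this is a single vertex. Otherwise it is the \emph{core tree}, in which the root degree has generating function
\[g(s)=\frac{e^{xs}-1-xs}{e^x-1-x},\]
and the number of children of every other ridge has generating function $g'(s)/K=(e^{xs}-1)/(e^x-1)$. The mean degree of $F_n$ tends to that of its limit, so the degrees are uniformly integrable and $|F'_n|=\alpha N+o(N)$. By \eqref{eqcycle},
\[\dim\ker A_{F_n}=\dim\ker A_{F'_n}=|F'_n|-N+\dim\ker A_{F'_n}^T.\]
So we have to prove that $\dim\ker A_{F'_n}^T\le(1-\alpha)N+o(N)$.

On a rooted tree, put $\xi_0=1$ and
\[\xi_{j+1}(Y)=\Big(1+\sum_{X\text{ child of }Y}\Big(\sum_{Y'\text{ child of }X}\xi_j(Y')\Big)^{-1}\Big)^{-1}.\]
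Suppose that $B_{2j}(G(F_n'),Y)$ is a tree and $A_{F'_n}^Tv=0$. For each child face $X$ of a ridge, the value of $v$ at this ridge is a signed sum of its values at the children of $X$. Induction and the Cauchy--Schwarz inequality give $v(Y)^2\le\xi_j(Y)\|v\|^2$. Hence $\xi_j(Y)$ bounds the diagonal entry at $Y$ of the orthogonal projection onto $\ker A_{F'_n}^T$. The $\xi_j$ decrease to a limit $\xi$, which satisfies the same recursion with $1/0=\infty$. Taking the trace of the projection, we see that it suffices to prove $\E\xi(o)=0$ for the root $o$ of the core tree.

Let $\xi^{(0)},\dots,\xi^{(k)}$ be independent copies of the value of $\xi$ at a non-root ridge of the core tree. Put $z=\Prob(\xi^{(0)}=0)$ and $S=\xi^{(1)}+\dots+\xi^{(k)}$. The children of the root carry independent copies $S_i$ of $S$. If one of them is $0$, then $\xi(o)=0$. Otherwise,
\[\xi(o)=1-\sum_i\frac{S_i^{-1}}{1+\sum_lS_l^{-1}}.\]
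Size-biasing the root degree, whose mean is $K$, gives
\[\E\xi(o)=g(1-z^k)-K\,\E\left[\frac{\xi^{(0)}}{\xi^{(0)}+S};\ \xi^{(0)}>0,\ S>0\right].\]
By exchangeability, the subtracted term is the probability that at least two of $\xi^{(0)},\dots,\xi^{(k)}$ are positive. Thus $\E\xi(o)=\Psi(z)$, where
\[\Psi(z)=g(1-z^k)-1+Kz^k-kz^K,\qquad\Psi'(z)=kKz^{k-1}\left(\frac{1-e^{-xz^k}}{1-e^{-x}}-z\right).\]

We claim that $\Psi\le0$ on $[0,1]$. We have $\Psi(0)=\Psi(1)=0$, and $\Psi'(z)<0$ for small $z>0$ because $k\ge2$. If $\Psi$ were positive somewhere, then $\Psi'$ would have two zeros in $(0,1)$. At such a zero, $w=xz^k\in(0,x)$ satisfies $w/(1-e^{-w})^k=x/(1-e^{-x})^k$. The logarithmic derivative of $w/(1-e^{-w})^k$ is $1/w-k/(e^w-1)$, which has only one positive zero. So this function takes each value at most twice, and one solution is $w=x$. Hence $\Psi'$ has at most one zero in $(0,1)$. This proves the claim and the lemma.
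\end{proof}

\subsection{The upper bound}

We now examine the limit $\mu_0$ provided by Theorem \ref{thmVar}. Call a ridge $Y$ \emph{$j$-loose} if every face $X$ at $Y$ has a ridge $Y'\ne Y$ with $\theta(Y',X)\le j$. Call it \emph{loose} if it is $j$-loose for some $j$. In particular, an isolated ridge is loose.

\begin{lemma}\label{lemLoose}
Under $\mu_0$, almost surely no ridge is loose and no face has two free edges.
\end{lemma}
\begin{proof}
A \emph{cocycle} of a tree is a function on the ridges that sums to zero around every face. Let $YX$ be free. By induction on $\theta$, there is a function with value $1$ at $Y$, with finite support on the side of $Y$ of this edge, which sums to zero around every face except $X$. Combining such functions, we see that a loose ridge, or a face with two free edges, yields a nonzero cocycle with finite support.

Suppose that such a cocycle exists with positive probability. Then for some even $r$ and some $T$ with $\mu_0(B_r\cong T)>0$, the tree $T$ has a nonzero cocycle supported within distance $r-2$ of its root. With high probability, $\Omega(N)$ ridges of $C_n$ have $T$ as their ball. After a change of signs, each of them gives a nonzero vector in $\ker A_{C_n}^T$. These vectors have supports of bounded size, and each ridge lies in boundedly many of the supports, as in Lemma \ref{lemLip}. So $\Omega(N)$ of them have disjoint supports. This contradicts $\dim\ker A_{C_n}^T=N-R=o(N)$.
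\end{proof}

Color the free edges of the limit tree by $\mm$, the other edges at their faces by $\uu$, and all remaining edges by $\cc$. An edge $oX$ at the root has color $\mm$ or $\cc$ if and only if no other edge at $X$ is free. Since the root is not loose, there is at least one such edge. If there is exactly one, then it is free. If there are more, then no edge at the root is free. Therefore the profile of the root almost surely satisfies
\begin{equation}\label{eqsupp}
d(\mm)=1,\ d(\cc)=0\qquad\text{or}\qquad d(\mm)=0,\ d(\cc)\ge2.
\end{equation}
Let $P$ be the law of this profile, and let $a=P(d(\mm)=0)$.

\begin{lemma}\label{lemPa}
We have $\Phi(0)\le\Sigma(P_a)$.
\end{lemma}
\begin{proof}
Define a local rule $\chi_j$ as follows. If exactly one edge at a face has $\theta\le j$, then it gets color $\mm$ and the other edges at this face get $\uu$. All remaining edges get $\cc$. By Lemma \ref{lemLoose}, we have $P_{\mu_0,\chi_j}\to P$, and the second moments are bounded. So $P$ is balanced and $\Phi(0)=\Sigma(\mu_0)\le\Sigma(P)$.

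Being balanced, $P$ has the same means, and the same $q_\phi$ and $D_\phi$, as $P_a$. By \eqref{eqsupp}, its support is contained in that of $P_a$. On the latter set, $\log(P_a(d)d!)$ is an affine function of $d$. Gibbs' inequality now gives
\[h(P)\le-\E_P\log(P_a(d)d!)=h(P_a).\qedhere\]
\end{proof}

To apply \eqref{eqmax}, we have to exclude small values of $a$. We do this by a switching argument.

\begin{lemma}\label{lemSwitch}
We have $a\ge1-1/k$.
\end{lemma}
\begin{proof}
Let $p_j$ be the $\mu_0$-probability that the root has an edge with $\theta=j$, and let $b_j=p_1+\dots+p_j$. The root has at most one free edge, so $b_j\uparrow1-a$. We will show that
\begin{equation}\label{eqswitch}
p_{j+1}\ge kb_jp_j .
\end{equation}
This is enough. If $k(1-a)>1$, take the least $j$ with $kb_j>1$. Then $p_j>0$, and by \eqref{eqswitch} the sequence $p_j,p_{j+1},\dots$ is increasing, which is impossible.

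Fix $j$. Consider the tuples $(C,Y,X,Y',X')$, where $C\in\mathcal C(n,k)$, and $YX$, $Y'X'$ are edges of $G(C)$, with the following properties.
\begin{enumerate}[(i)]
\item The set $X^*=Y\cup Y'$ has $K$ elements, and the balls of radius $2j+4$ around its $K$ ridges in $G(C)$ are disjoint trees.
\item No ridge of $X^*$ is $j$-loose in $G(C)$.
\item We have $\theta(Y,X)=j$ and $\theta(Y',X')\le j$.
\end{enumerate}
There are $Nk(n-k)$ pairs $(Y,Y')$ with $|Y\cup Y'|=K$. For each of them, (i) and (ii) hold for almost all $C$, by Lemmas \ref{lemSpread} and \ref{lemLoose}. By Lemma \ref{lemInd}, the number of tuples is at least $|\mathcal C(n,k)|\,Nn\,(kp_jb_j-o(1))$.

Given such a tuple, let $C^*=(C\setminus\{X\})\cup\{X^*\}$. By (i), apart from the branch through $X$, the branches hanging from the ridges of $X^*$ are unchanged up to depth $2j+4$. So in $G(C^*)$, we have $\theta(Y,X^*)=j$. By \eqref{eqcycle}, a vector in $\ker A_{C^*}$ vanishes at $X^*$, and hence it vanishes everywhere. Thus $C^*$ is a hypertree.

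By (ii), the ridges $Y''\ne Y,Y'$ of $X^*$ have $\theta(Y'',X^*)>j$ in $G(C^*)$. In the recursion \eqref{eqtheta} for the edge $Y'X'$, the face $X^*$ therefore contributes $j$, and this minimum is attained only at $Y$. By (iii), every other face contributes at most $j-1$. So $\theta(Y',X')=j+1$ in $G(C^*)$, and the triple $(C^*,Y',X')$ determines $X^*$ and $Y$. To recover the whole tuple, it remains to choose $X\supset Y$, which can be done in at most $n$ ways. By uniform integrability of the degrees, there are $|\mathcal C(n,k)|\,N(p_{j+1}+o(1))$ triples with $\theta(Y',X')=j+1$. Comparing the two counts gives \eqref{eqswitch}.
\end{proof}

Lemmas \ref{lemPa} and \ref{lemSwitch}, together with \eqref{eqmax}, give $\Phi(0)\le\Sigma(P_\alpha)$. By Lemmas \ref{lemFree} and \ref{lemRank}, we can apply Lemma \ref{lemCrit} to the law of $\mathbb T_{k,\alpha}$ with $s=\Sigma(P_\alpha)$. So this law is $\mu_0$. Proposition \ref{propComplete} also gives $\Phi(0)\ge\Sigma(P_\alpha)$. Hence $e^{\Phi(0)}=e^\alpha/(1+k\alpha)$, and the formula for $|\mathcal C(n,k)|$ follows from Theorem \ref{thmVar}(b). This completes the proofs of Theorems \ref{thmUnif} and \ref{thmMain}. \qed

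\section{The proof of Theorem \ref{thmColl}}

We show that every collapsible hypertree contains a member of a small family of complexes, and then we apply Lemma \ref{lemSpread}. A similar distinction between heavy and light simplices was used by Aronshtam, Linial, \L uczak and Meshulam \cite{ALLM} to count small cores.

Let $C$ be collapsible. Reversing the collapses, we can list its faces as $X_1,\dots,X_R$ and find ridges $Y_i\subset X_i$ such that $Y_i\not\subset X_l$ for $l<i$. Let $S_0$ be the set of the remaining $N-R$ ridges. Every ridge of $X_i$ other than $Y_i$ lies in $S_0\cup\{Y_1,\dots,Y_{i-1}\}$.

Fix a small $\sigma>0$, and put $m=\lfloor\sigma N\rfloor$ and $\delta=\sigma^{1/(2k-2)}$. In this section, implied constants depend only on $k$, and $n$ is large in terms of $\sigma$. Start with $S=S_0$. In each step, take the lexicographically first untested face $X$ of the simplex that has exactly one ridge $Y$ outside $S$, and test whether $X\in C$. If it is, add $Y$ to $S$. The procedure cannot get stuck before $S$ contains every ridge, since the least $i$ with $Y_i\notin S$ provides a face $X_i$ to test. Stop after $m$ positive answers, and let $F\subset C$ be the set of faces found. From now on $S$ denotes the final set, so $|S|\le2m$.

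Call a vertex $v\in[n]$ \emph{heavy} if the number $n_v$ of ridges of $S$ containing it exceeds $\sqrt\sigma\,n^{k-1}$, and \emph{light} otherwise. There are $O(\sqrt\sigma\,n)$ heavy vertices. The \emph{level} of a ridge is its number of heavy vertices, and the level of a test is the level of its ridge $Y$. Let $m_j$ be the number of positive tests of level $j$, where $m_{k+1}=0$. We bound the number of all tests $X=Y\cup\{v\}$ of level $j$ by distinguishing three cases.
\begin{enumerate}
\item The vertex $v$ is light. All the ridges of $X$ that contain $v$ are in $S$. By the Kruskal--Katona theorem, a given $v$ occurs in $O(n_v^{k/(k-1)})=O(\delta nn_v)$ such tests. In total there are $O(\delta nm)$ of them.
\item All the vertices of $X$ are heavy. There are $O(\sigma^{K/2}n^K)=O(\delta nm)$ such faces, since $k\ge2$.
\item The vertex $v$ is heavy and $Y$ has a light vertex $w$. Then $X\setminus\{w\}$ is a ridge of level $j+1$ in $S$. There are at most $n(m_{j+1}+|S_0|)$ such faces.
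\end{enumerate}
So the number of tests of level $j$ is at most $M_j=\lceil c_kn(m_{j+1}+\delta m)\rceil$, where $c_k$ depends only on $k$.

There are $e^{o(N)}$ choices for $S_0$, the set of heavy vertices and the numbers $m_j$. Given these, we can replay the procedure, and so recover $F$, from the positions of the positive answers among the tests of each level. With $s_j=m_j/m$, the number of possible positions is at most
\[\prod_{j=0}^k\binom{M_j}{m_j}\le\Big(O(n)\prod_{j=0}^k(s_{j+1}+\delta)^{s_j}\Big)^m,\]
where we used $\prod_js_j^{-s_j}\le K$.

Let $\gamma(\delta)$ be the maximum of $\prod_{j=0}^k(s_{j+1}+\delta)^{s_j}$ over all probability vectors $(s_0,\dots,s_k)$, where $s_{k+1}=0$. Then $\gamma(\delta)\to0$ as $\delta\to0$. To see this, take a convergent sequence of maximizers, and let $j$ be the largest index for which $s_j$ has a positive limit. The $j$-th factor tends to $0$, and the other factors are at most $2$.

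By Lemma \ref{lemSpread}, each possible $F$ is contained in $C_n$ with probability at most $(eK/n)^m$. Therefore, $C_n$ is collapsible with probability at most $e^{o(N)}\big(O(\gamma(\delta))\big)^m$. For a small enough $\sigma$, this is at most $e^{o(N)}2^{-m}$, which proves the theorem. \qed

\section{Open questions}

\begin{problem}
Is there an explicit description of $\mu_\beta$ for $0<\beta<2$? Does the local weak limit exist for $\beta\notin[0,2]$?
\end{problem}

We used the assumption $0\le\beta\le2$ both for strong log-concavity and in Lemma \ref{lemExt}.

\begin{problem}
Does Theorem \ref{thmVar}(c) hold for $\beta=0$?
\end{problem}

The upper bound is \eqref{eqtors}. Our argument gives no lower bound on the torsion of a uniform hypertree.

\begin{problem}
Let $p$ be a prime. Does Theorem \ref{thmUnif} remain true if we only consider the hypertrees with $H_{k-1}(C;\mathbb F_p)=0$?
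\end{problem}

The proof of Lemma \ref{lemRank} uses orthogonal projections, so it does not apply in positive characteristic.

\end{document}
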